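\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\def\C{\mathbb C}
\def\d{\mathrm{d}}
\def\E{\mathbb E}
\def\H{\mathcal H}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\e{\mathop{\mathrm{e}}\nolimits}
\def\lone{\mathop{\mathrm{L}^1}\nolimits}
\def\ltwo{\mathop{\mathrm{L}^2}\nolimits}
\def\Const{{\rm Const.}\;\!}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Lebesgue spectrum for time changes of linear flows: the analytic case}
\author{Claude}
\date{Autonomous unpublished manuscript}
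\maketitle

\begin{abstract}
On every torus of dimension at least three, we exhibit real-analytic time changes of
minimal linear flows with Lebesgue spectrum of infinite multiplicity. This settles the
Lebesgue case of a problem going back to Kolmogorov, and the dimension is optimal. The
examples are explicit. They are also typical: for a dense set of frequency vectors, any
$C^3$ time change on $\T^3$ acquires countable Lebesgue spectrum with probability one
under an arbitrarily small random entire perturbation. The proofs combine time operators
for the periodic approximants of the flow, an $\lone$ bound for truncated spectral
densities, and a second moment estimate.
\end{abstract}

\tableofcontents

\section{Introduction and main results}\label{section_intro}

Time changes of linear flows on tori are among the oldest objects of smooth ergodic
theory (see the surveys \cite{FK18,KL20,KT06}). Kolmogorov proved that an analytic time
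change of a Diophantine flow on $\T^2$ is conjugate to a linear flow \cite{Kol53}, and he
raised in 1954 the problem of determining which spectra occur in general \cite{Kol54}.
Continuous spectrum was later obtained by Shklover \cite{Shk67}, and mixed spectrum by
Fayad, Katok and Windsor \cite{FKW01}. On $\T^2$, Katok showed that a sufficiently smooth
time change always has singular spectrum \cite{Kat67}. On $\T^3$, Fayad constructed
analytic time changes which are mixing \cite{Fay02}, and smooth ones which are mixing
with purely singular spectrum \cite{Fay06}. The Lebesgue case of the problem has remained
open: we know of no published analytic or $C^\infty$ time change of a linear flow whose
spectrum has an absolutely continuous component. Our aim is to show that countable
Lebesgue spectrum does occur for analytic time changes in every dimension $d\ge3$.

The setting is as follows. Given $\omega\in\R^d$ with rationally independent components
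and a $C^1$ function $\tau:\T^d\to(0,\infty)$, the vector field $\omega/\tau$ generates a
flow $\{\Phi_t\}_{t\in\R}$ which preserves the measure $\tau\,\d z$. The operators
$F\mapsto F\circ\Phi_t$ form a unitary group $\e^{itH}$ in
$\H:=\ltwo(\T^d,\tau\,\d z)$, and the kernel of $H$ consists of the constants. The flow
has \emph{countable Lebesgue spectrum} if the restriction of $H$ to the
orthocomplement of the constants is unitarily equivalent to multiplication by $\lambda$
in $\ltwo\big(\R,\d\lambda;\ell^2(\N)\big)$.

Take for instance $\omega=(\alpha_1,\alpha_2,1)$. Let $p_1/q_1,p_3/q_3,\ldots$ be
consecutive convergents of $\alpha_1$, let $p_2/q_2,p_4/q_4,\ldots$ be consecutive
convergents of $\alpha_2$, and suppose that $q_{j+1}\ge\exp(q_j^3)$ for all $j$. Such
pairs $(\alpha_1,\alpha_2)$ are dense in $\R^2$. Then, the time change given by the entire
function
\begin{equation}\label{eq_example}
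\tau(z)=1+\sum_{j\text{ odd}}\e^{-q_j^2}\cos\big(2\pi(q_jz_1-p_jz_3)\big)
+\sum_{j\text{ even}}\e^{-q_j^2}\cos\big(2\pi(q_jz_2-p_jz_3)\big)
\end{equation}
has countable Lebesgue spectrum. This is a special case of our main result, Theorem
\ref{thm_main}. That theorem also allows one to replace the constant $1$ in
\eqref{eq_example} by an arbitrary $C^3$ function, large enough to keep $\tau$ positive.
If the amplitudes and phases of the cosines are chosen at random, then the spectrum is
almost surely countable Lebesgue. Thus, for these frequency vectors, countable Lebesgue
spectrum is typical in a sense close to prevalence \cite{HSY92}, and in particular it is
dense among analytic time changes (Theorem \ref{thm_analytic}).

The paper is organised as follows. In Section \ref{section_densities}, we write the
spectral measures of $H$ as limits of truncated densities $w_N$, we bound these densities
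in $\lone$ uniformly in $N$ (Lemma \ref{lemma_densities}), and we state our assumptions.

In Section \ref{section_time}, we write an integration by parts in terms of the time operator of Sambou and Tiedra de Aldecoa
\cite{ST19}, which has a self-adjoint antecedent in \cite{RT12}. If a unitary operator
$U_0$ commutes with its conjugates by $\e^{ixQ}$, then the operator $Q$ has a conserved
velocity. Dividing $Q$ by this velocity gives, away from the critical values, a time
operator $T$ with
\begin{equation}\label{eq_weyl_intro}
TU_0^s=U_0^s(T-s).
\end{equation}
We do not have such a structure for the flow $\Phi_t$ itself, but we have it for each of
its periodic approximants. The time operator of the $j$-th approximant controls one range
of times (Proposition \ref{prop_time}), after which the next one takes over in the other
coordinate direction.

In Section \ref{section_summation}, we sum over these ranges and prove that the densities
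$w_N$ converge in $\lone$, locally in $\R\setminus\{0\}$, along a suitable sequence
(Theorem \ref{thm_summation}). In Section \ref{section_Lebesgue}, we determine the
multiplicity and give the applications to analytic flows.

Let us indicate how these arguments relate to earlier ones.
\begin{enumerate}
\item[$\bullet$] Frequency vectors with interlaced denominators were introduced by Yoccoz
\cite{Yoc95}, and shearing alternately in two directions is the mechanism by which Fayad
obtained mixing \cite{Fay02}. We take both from these works. Our explicit examples include
flows of the form considered in \cite{Fay02} (see Example \ref{ex_explicit}).
\item[$\bullet$] Absolute continuity is known for time changes of horocycle flows
\cite{FU12,Tie12} and for Kochergin flows with a strongly degenerate rest point
\cite{FFK21}. The proofs use a single conjugate operator or square integrable
correlations. Here the shear vanishes on a critical set which changes from one range of
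times to the next. We therefore estimate the densities in $\lone$, where a critical set
can be removed at a cost independent of the length of the range.
\item[$\bullet$] For a general function $\tau$, the harmonics depending on both $z_1$ and
$z_2$ can cancel the shear while one time operator takes over from the other. We treat
these times with a second moment estimate, in the spirit of the theory of random series
\cite{Kah85}.
\item[$\bullet$] Testing the multiplicity on functions supported in thin flow boxes is an
idea of Fayad, Forni and Kanigowski \cite{FFK21}. We use an $\lone$ version of it.
\end{enumerate}

Apart from textbook facts, the proofs are self-contained. They say nothing about finite
Lebesgue multiplicity, for which we refer to the recent construction of a $C^\infty$
diffeomorphism of $\T^3$ with simple Lebesgue spectrum \cite{OAI26}.

\section{Time changes and spectral densities}\label{section_densities}

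In this section, we introduce the truncated spectral densities, and then the class of
flows that we study. We set $\T^d:=\R^d/\Z^d$ and
$\langle\zeta\rangle:=(1+|\zeta|^2)^{1/2}$. We write $\|\cdot\|_2$ and
$\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $\ltwo(\T^d,\d z)$.
Scalar products are antilinear in the first argument.

For the moment, let $\omega\in\R^d$ be any nonzero vector and $\tau\in C^1(\T^d)$ any
positive function. The time which the flow takes to go from $z$ to $z+s\omega$ is
$$
\Theta_s(z):=\int_0^s\d r\,\tau(z+r\omega).
$$
Let $E^H$ be the spectral measure of $H$. For $u,v\in C(\T^d)$, $s,\lambda\in\R$ and
$N\ge1$, we define
\begin{align*}
\sigma[u,v]&:=\big\langle u/\tau,E^H(\;\!\cdot\;\!)(v/\tau)\big\rangle_\H,\\
c_s[u,v](\lambda)&:=\int_{\T^d}\d z\,\overline{u(z)}\,v(z+s\omega)
\e^{-i\lambda\Theta_s(z)},\\
w_N[u,v](\lambda)&:=\frac1{2\pi}\int_\R\d s\,\psi(s/N)\,c_s[u,v](\lambda).
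\end{align*}
Here $\psi(s):=2\Lambda(s/2)-\Lambda(s)$ with $\Lambda(s):=\max\{1-|s|,0\}$. Thus
$0\le\psi\le1$, $\psi=1$ on $[-1,1]$ and $\psi=0$ outside $[-2,2]$. We omit the argument
$[u,v]$ when no confusion can arise.

\begin{Lemma}[Truncated densities]\label{lemma_densities}
Let $u,v\in C(\T^d)$.
\begin{enumerate}
\item[(a)] For each $\varphi\in C^\infty_{\rm c}(\R)$, one has
$\lim_{N\to\infty}\int_\R\d\lambda\,\varphi(\lambda)w_N(\lambda)=\int_\R\varphi\,\d\sigma$.
\item[(b)] For each $N\ge1$, one has
$\|w_N\|_{\lone(\R)}\le3\;\!(\min\tau)^{-1}\|u\|_2\|v\|_2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Let $\widehat\varphi(t):=\int_\R\d\lambda\,\e^{-i\lambda t}\varphi(\lambda)$. The
spectral theorem and the change of variable $t=\Theta_s(z)$ give
\begin{align*}
2\pi\int_\R\varphi\,\d\sigma
&=\int_{\T^d}\d z\,\overline{u(z)}\int_\R\d t\,\widehat\varphi(t)\,(v/\tau)(\Phi_tz)\\
&=\int_{\T^d}\d z\,\overline{u(z)}\int_\R\d s\,\widehat\varphi\big(\Theta_s(z)\big)
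v(z+s\omega).
\end{align*}
The quantity $2\pi\int_\R\d\lambda\,\varphi\,w_N$ equals the last expression with the
additional factor $\psi(s/N)$. Since $|\Theta_s|\ge|s|\min\tau$, dominated convergence
applies.

(b) Set
$$
(S_Nu)(z,\lambda):=\int_0^N\d s\,u(z+s\omega)\e^{-i\lambda\Theta_s(z)}
=\int_0^{\Theta_N(z)}\d t\,(u/\tau)(\Phi_tz)\e^{-i\lambda t}.
$$
The identity $\Theta_{r'}(z)-\Theta_r(z)=\Theta_{r'-r}(z+r\omega)$ implies that
$$
f_N(\lambda):=\frac1{2\pi}\int_\R\d s\,\Lambda(s/N)c_s(\lambda)
=\frac1{2\pi N}\int_{\T^d}\d z\,\overline{(S_Nu)(z,\lambda)}\,(S_Nv)(z,\lambda).
$$
By Plancherel's theorem in the variable $t$, we have
$$
\int_{\T^d}\d z\int_\R\d\lambda\,|S_Nu|^2
=2\pi\int_{\T^d}\d z\int_0^N\d s\,\big(|u|^2/\tau\big)(z+s\omega)
\le\frac{2\pi N}{\min\tau}\,\|u\|_2^2.
$$
So $\|f_N\|_{\lone(\R)}\le(\min\tau)^{-1}\|u\|_2\|v\|_2$ by the Cauchy-Schwarz
inequality, and the claim follows because $w_N=2f_{2N}-f_N$.
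\end{proof}

From now on, $d\ge3$. We set $\iota(j):=1$ for $j$ odd and $\iota(j):=2$ for $j$ even.

\begin{Assumption}[Frequencies]\label{ass_frequencies}
The vector $\omega=(\alpha_1,\alpha_2,1,\beta)$, with $\beta\in\R^{d-3}$, has rationally
independent components. The reduced fractions $p_1/q_1,p_3/q_3,\ldots$ are consecutive
convergents of $\alpha_1$, the reduced fractions $p_2/q_2,p_4/q_4,\ldots$ are consecutive
convergents of $\alpha_2$, and
$$
2\le q_1<q_2<\cdots,\qquad\lim_{j\to\infty}\frac{\log q_{j+1}}{\log q_j}=\infty.
$$
\end{Assumption}

Let $e_1,\ldots,e_d$ be the standard basis of $\R^d$, and set
$$
k_j:=q_je_{\iota(j)}-p_je_3,\qquad\delta_j:=k_j\cdot\omega=q_j\alpha_{\iota(j)}-p_j.
$$
The standard estimates for convergents read
\begin{equation}\label{eq_delta}
(2q_{j+2})^{-1}<|\delta_j|<q_{j+2}^{-1}.
\end{equation}

\begin{Remark}\label{rem_dense}
Any two finite continued fractions can be extended by choosing large partial quotients
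alternately. So the pairs $(\alpha_1,\alpha_2)$ with $q_{j+1}\ge\exp(q_j^3)$ are dense in
$\R^2$. For these pairs, the numbers $\alpha_1,\alpha_2,1$ are rationally independent.
Indeed, suppose that $m_1\alpha_1+m_2\alpha_2\in\Z$ with $m_1,m_2\in\Z$. Replacing
$\alpha_{\iota(j)}$ and $\alpha_{\iota(j+1)}$ by $p_j/q_j$ and $p_{j+1}/q_{j+1}$ changes
this number by $O(q_{j+2}^{-1})$, which is less than $(q_jq_{j+1})^{-1}$ for $j$ large.
So the new number is still an integer, and $q_{j+1}$ divides $m_{\iota(j+1)}q_j$. For $j$
large, this forces $m_{\iota(j+1)}=0$, and thus $m_1=m_2=0$. It follows that Assumption
\ref{ass_frequencies} holds for these pairs and almost every $\beta$.
\end{Remark}

We regard functions on $\T^3$ as functions on $\T^d$ of the first three variables.

\begin{Assumption}[Time change]\label{ass_change}
One has
$$
\tau(z)=\tau_*(z)+\re\sum_{j\ge1}\xi_ja_j\e^{2\pi ik_j\cdot z},
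$$
where $\tau_*\in C^3(\T^3;\R)$, and where the numbers $a_j\in\C\setminus\{0\}$ satisfy
\begin{equation}\label{eq_amplitudes}
\sum_{j\ge1}|a_j|<\min\tau_*,\qquad\sum_{j\ge1}q_j^3|a_j|<\infty,\qquad
\lim_{j\to\infty}\frac{\log|a_j|}{\log q_{j+1}}=0.
\end{equation}
Moreover, one of the following holds:
\begin{enumerate}
\item[(D)] The function $\tau_*$ is constant, and $\xi_j=1$ for all $j$.
\item[(R)] The $\xi_j$ are independent complex random variables with a common $C^\infty$
density supported in the unit disc.
\end{enumerate}
\end{Assumption}

The quantities $\|\tau\|_{C^3}$ and $(\min\tau)^{-1}$ are then bounded uniformly in the
$\xi_j$. We write $\E$ for the expectation. In the deterministic case (D), the symbol $\E$
and the words ``almost surely'' are to be ignored.

\section{Time operators for the periodic approximants}\label{section_time}

In this section, we approximate the flow by flows which are periodic in the first three
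variables, and we estimate the densities of the latter with the help of time operators.

The following conventions are in force until the end of Section
\ref{section_multiplicity}. Assumptions \ref{ass_frequencies} and \ref{ass_change} are
satisfied, $K\in\N$ is fixed with $K\ge2$, and
$$
J:=\{\lambda\in\R\mid K^{-1}\le|\lambda|\le K\}.
$$
The index $j$ is large enough, and
$$
q:=q_{j+1},\qquad N_j:=q_{j+1}^{1/4}.
$$
Constants may depend on $K$ and on the data in the two assumptions, but not on $j$, on the
values of the $\xi_j$, or on the test functions $u,v$. We write $q^{o(1)}$ for any
sequence $\gamma_j>0$, depending on the same data only, with
$\log\gamma_j/\log q_{j+1}\to0$. Constants, as well as $q_j$, $|a_j|^{-1}$,
$|a_{j-1}|^{-1}$ and $\log q$, are of this form.

Let $\omega^j$ be the vector obtained from $\omega$ by replacing $\alpha_{\iota(j)}$ by
$p_j/q_j$ and $\alpha_{\iota(j+1)}$ by $p_{j+1}/q_{j+1}$. We denote by $\Theta_s^j$,
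$c_s^j$ and $w_N^j$ the objects of Section \ref{section_densities} for the pair
$(\omega^j,\tau)$.

\begin{Lemma}\label{lemma_approx}
For $u,v\in C^1(\T^d)$ and $1\le N\le N_{j+1}$, one has
$$
\big\|w_N-w_N^j\big\|_{\lone(J)}\le\Const q_{j+2}^{-1/4}\|u\|_{C^1}\|v\|_{C^1}.
$$
\end{Lemma}

\begin{proof}
We have $|\omega-\omega^j|\le2q_{j+2}^{-1}$ by \eqref{eq_delta}. Therefore
$\|\Theta_s-\Theta_s^j\|_\infty\le\Const s^2q_{j+2}^{-1}$, and
$$
\big|c_s(\lambda)-c_s^j(\lambda)\big|
\le\Const(1+s^2)\,q_{j+2}^{-1}\|u\|_{C^1}\|v\|_{C^1},\quad\lambda\in J.
$$
It remains to integrate over $|s|\le2N_{j+1}=2q_{j+2}^{1/4}$.
\end{proof}

Let $P_j$ be the least common multiple of $q_j$ and $q_{j+1}$, so that
$q\le P_j\le q_j\;\!q$. The function $r\mapsto\tau(z+r\omega^j)$ is $P_j$-periodic.
Omitting the index $j$, we set
$$
\partial:=\frac\partial{\partial z_{\iota(j)}},\qquad
\overline\tau(z):=\frac1{P_j}\int_0^{P_j}\d r\,\tau(z+r\omega^j),\qquad
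V:=\partial\;\!\overline\tau,\qquad b_s:=\Theta_s^j-s\;\!\overline\tau.
$$
We also set $R_j:=q_j$ in case (D) and $R_j:=P_j$ in case (R), and
$$
\|u\|_{(j)}:=\|u\|_2+\|\partial u\|_2+\|\partial^2u\|_2.
$$
The function $V$ plays the role of a velocity. Point (b) of the next lemma says that its
critical set is small.

\begin{Lemma}[Velocity]\label{lemma_V}
\begin{enumerate}
\item[(a)] One has $\|V\|_{C^2}\le{\rm Const.}$, and for all $s\in\R$
$$
\|\partial b_s\|_\infty+\|\partial^2b_s\|_\infty\le\Const\dist(s,R_j\Z).
$$
\item[(b)] For $u\in C^2(\T^d)$ and $\eta>0$, one has
$$
\E\int_{\{|V|\le2\eta\}}\d z\,|u(z)|^2\le\Const\eta\;\!|a_j|^{-1}\|u\|_{(j)}^2.
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The first bound is clear. In case (D), the function $\partial\tau$ depends only on
$z_{\iota(j)}$ and $z_3$. So, in both cases, $r\mapsto(\partial\tau)(z+r\omega^j)$ is
$R_j$-periodic with mean $V(z)$. Consequently,
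$$
s\mapsto(\partial b_s)(z)=\int_0^s\d r\,\big((\partial\tau)(z+r\omega^j)-V(z)\big)
$$
is $R_j$-periodic, vanishes at $s=0$ and has a bounded derivative. The same holds for
$\partial^2b_s$.

(b) Since $k_j\cdot\omega^j=0$, the $j$-th harmonic is unchanged by the averaging. Thus
$$
V(z)=V_0(z)-2\pi q_j\im\big(\xi_ja_j\e^{2\pi ik_j\cdot z}\big),
$$
with $V_0$ independent of $\xi_j$. In case (R), the variable $\xi_j$ has a bounded density
supported in the unit disc. So, for each $z$, the probability that $|V(z)|\le2\eta$ is at
most $\Const\eta|a_j|^{-1}$, and the claim follows from Fubini's theorem.

In case (D), we have $V_0=0$. Indeed, the harmonics with $\iota(l)\ne\iota(j)$ are
annihilated by $\partial$. Those with $\iota(l)=\iota(j)$ and $l\ne j$ have mean zero,
because $k_l\cdot\omega^j=q_lp_j/q_j-p_l\ne0$. So, on each circle parallel to
$e_{\iota(j)}$, the set $\{|V|\le2\eta\}$ has length at most $\Const\eta|a_j|^{-1}$. On
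such a circle, $\sup|u|^2\le\Const\int\big(|u|^2+|\partial u|^2\big)$, and it remains to
integrate over the other variables.
\end{proof}

Now fix $\lambda\in J$, and consider in $\ltwo(\T^d,\d z)$ the operators
$$
U_0^s:=\e^{-i\lambda s\overline\tau},\qquad Q:=-i\partial,\qquad
T:=\frac1{2\lambda}\big(QV^{-1}+V^{-1}Q\big),
$$
where $T$ acts on $C^1$ functions with support in $\{V\ne0\}$. The conjugates of $U_0$ by
$\e^{ixQ}$ are multiplication operators, so they commute, and $T$ is the time operator of
\cite[Sec.~4]{ST19} for the pair $(U_0,Q)$. We check directly the properties that we need.
Choose $\chi_0\in C^\infty(\R;[0,1])$ equal to $0$ on $[-1,1]$ and to $1$ outside
$[-2,2]$, and set $\chi:=\chi_0(V/\eta)$ for $\eta\in(0,1)$.

\begin{Lemma}[Time operator]\label{lemma_T}
\begin{enumerate}
\item[(a)] The operator $T$ is symmetric and satisfies \eqref{eq_weyl_intro} for all
$s\in\R$.
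\item[(b)] For $u,v\in C^2(\T^d)$ and $s\ne0$, one has
$$
\big|c_s^j[\chi^2u,v](\lambda)\big|
\le\Const\eta^{-4}s^{-2}\big\langle\dist(s,R_j\Z)\big\rangle^2\|u\|_{(j)}\|v\|_{(j)}.
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The symmetry follows by integration by parts. Since $[Q,U_0^s]=-\lambda sVU_0^s$, we
have $[T,U_0^s]=-s\;\!U_0^s$.

(b) We have $c_s^j[\chi^2u,v](\lambda)=\langle\varphi_1,U_0^s\varphi_2\rangle$ with
$$
\varphi_1:=\chi u,\qquad\varphi_2:=\chi\,v(\;\!\cdot\;\!+s\omega^j)\e^{-i\lambda b_s}.
$$
Both functions are of class $C^2$ and are supported in $\{|V|\ge\eta\}$. Using (a) twice,
we obtain
$$
s^2\langle\varphi_1,U_0^s\varphi_2\rangle
=\langle T^2\varphi_1,U_0^s\varphi_2\rangle-2\langle T\varphi_1,U_0^sT\varphi_2\rangle
+\langle\varphi_1,U_0^sT^2\varphi_2\rangle.
$$
Now, $T=-i\lambda^{-1}\big(V^{-1}\partial+\frac12\partial(V^{-1})\big)$. On
$\{|V|\ge\eta\}$, Lemma \ref{lemma_V}(a) gives for $m=0,1,2$
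\begin{gather*}
|\partial^m(V^{-1})|\le\Const\eta^{-1-m},\qquad|\partial^m\chi|\le\Const\eta^{-m},\\
|\partial^m\e^{-i\lambda b_s}|\le\Const\big\langle\dist(s,R_j\Z)\big\rangle^m.
\end{gather*}
So, by the Leibniz rule,
$$
\|T^m\varphi_1\|_2\le\Const\eta^{-2m}\|u\|_{(j)},\qquad
\|T^m\varphi_2\|_2\le\Const\eta^{-2m}\big\langle\dist(s,R_j\Z)\big\rangle^m\|v\|_{(j)},
$$
and the claim follows.
\end{proof}

Let $\Sigma_j[u,v]$ be the set of $s\in\R$ such that
$\overline u\,v(\;\!\cdot\;\!+s\omega^j)$ does not vanish identically.

\begin{Proposition}\label{prop_time}
For $u,v\in C^2(\T^d)$ and $1\le N\le N'$, one has
$$
\E\,\big\|w^j_{N'}-w^j_N\big\|_{\lone(J)}
\le q^{o(1)}\big(q^{-1/40}+q^{1/5}I\big)\|u\|_{(j)}\|v\|_{(j)},
$$
with
$$
I:=\int_{\Sigma_j[u,v]\cap\{|s|\ge N\}}\d s\,s^{-2}\big\langle\dist(s,R_j\Z)\big\rangle^2.
$$
\end{Proposition}

\begin{proof}
Take $\eta:=q^{-1/20}$, and write $u=(1-\chi^2)u+\chi^2u$. The first term vanishes outside
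$\{|V|\le2\eta\}$. By Lemma \ref{lemma_densities}(b) for the pair $(\omega^j,\tau)$ and by
Lemma \ref{lemma_V}(b), its contribution is at most
$$
\Const\E\,\|(1-\chi^2)u\|_2\|v\|_2
\le\Const\big(\eta|a_j|^{-1}\big)^{1/2}\|u\|_{(j)}\|v\|_2.
$$
For the second term, we note that $\psi(s/N')-\psi(s/N)$ is bounded by $1$ in modulus and
vanishes for $|s|\le N$, and that $c_s^j[\chi^2u,v]=0$ for $s\notin\Sigma_j[u,v]$. So Lemma
\ref{lemma_T}(b) bounds its contribution by $\Const\eta^{-4}I\,\|u\|_{(j)}\|v\|_{(j)}$.
\end{proof}

\section{Summation over the time scales}\label{section_summation}

In this section, we prove that the densities $w_{N_j}$ converge. In case (D), the results
of Section \ref{section_time} cover all the times between $N_j$ and $N_{j+1}$. In case
(R), we use them for the times larger than $q^3$, and we begin with the remaining ones.

\subsection{Averaging over the amplitudes}

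The following estimate uses the harmonics $j-1$ and $j$ together, and it is insensitive to
the rest of $\tau$.

\begin{Lemma}\label{lemma_average}
In case (R), one has for $u,v\in C(\T^d)$
$$
\E\,\big\|w_{q^3}-w_{N_j}\big\|_{\lone(J)}\le q^{-1/8+o(1)}\|u\|_\infty\|v\|_\infty.
$$
\end{Lemma}

\begin{proof}
(i) We first show that, for $R\ge0$ and $Z\in\C$,
\begin{equation}\label{eq_circle}
\int_{-1/2}^{1/2}\d\theta\,\big\langle R\e^{2\pi i\theta}-Z\big\rangle^{-3}
\le\Const\langle R\rangle^{-1}\big\langle R-|Z|\big\rangle^{-2}.
\end{equation}
We may assume that $Z\ge0$, so that
$|R\e^{2\pi i\theta}-Z|^2=(R-Z)^2+4RZ\sin^2(\pi\theta)$. If $R\le1$ or $Z\le R/2$, then
$\langle R\rangle\le2\langle R-Z\rangle$, and it suffices to drop the last term. Otherwise
that term is at least $8R^2\theta^2$, and \eqref{eq_circle} follows by integration.

(ii) Fix $\lambda\in J$, and assume that $\|u\|_\infty=\|v\|_\infty=1$. For
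$l\in\{j-1,j\}$, set
$$
Z_l(s,z):=\e^{2\pi ik_l\cdot z}\int_0^s\d r\,\e^{2\pi ir\delta_l},\qquad
\kappa_l(s):=|Z_l(s,z)|=\frac{|\sin(\pi s\delta_l)|}{\pi|\delta_l|}.
$$
Then $\Theta_s(z)$ is the sum of $\sum_{l=j-1}^j\re\big(\xi_la_lZ_l(s,z)\big)$ and of a
term independent of $\xi_{j-1}$ and $\xi_j$. As the density of $\xi_l$ is smooth, we have
$\big|\E\e^{-i\re(\xi_l\zeta)}\big|\le\Const\langle\zeta\rangle^{-3}$ for $\zeta\in\C$.
Since $\langle\lambda a_l\zeta\rangle\ge\min\{1,|\lambda a_l|\}\langle\zeta\rangle$, we
infer that
$$
\Big|\E\e^{-i\lambda(\Theta_s(z)-\Theta_{s'}(z'))}\Big|
\le q^{o(1)}\prod_{l=j-1}^j\big\langle Z_l(s,z)-Z_l(s',z')\big\rangle^{-3}.
$$
The vectors $k_{j-1}$ and $k_j$ are linearly independent, so the map
$z\mapsto(k_{j-1}\cdot z,k_j\cdot z)$ sends the Haar measure of $\T^d$ to that of $\T^2$.
The function $\psi(s/q^3)-\psi(s/N_j)$ is bounded by $1$ in modulus and vanishes outside
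$S:=\{N_j\le|s|\le2q^3\}$. Expanding the square and integrating over $z$ with the help of
\eqref{eq_circle}, we get
\begin{equation}\label{eq_second}
\E\,\big|w_{q^3}(\lambda)-w_{N_j}(\lambda)\big|^2
\le q^{o(1)}\int_S\d s\int_S\d s'\,
\frac{\big\langle\kappa_j(s)-\kappa_j(s')\big\rangle^{-2}}
{\langle\kappa_j(s)\rangle\,\langle\kappa_{j-1}(s)\rangle}.
\end{equation}

(iii) For $s\in S$, \eqref{eq_delta} gives
$\big|\kappa_j(s)-|s|\big|\le\Const q^9q_{j+2}^{-2}\le1$. So the integral over $s'$ in
\eqref{eq_second} is bounded by
$\Const|s|^{-1}\langle\kappa_{j-1}(s)\rangle^{-1}$. Next, let $L:=|\delta_{j-1}|^{-1}$.
We have $q<L<2q$ by \eqref{eq_delta}, and
$\kappa_{j-1}(s)\ge\frac2\pi\dist(s,L\Z)$. Splitting $S$ according to the nearest multiple
$nL$ of $L$, we obtain
$$
\int_S\frac{\d s}{|s|\,\langle\kappa_{j-1}(s)\rangle}
\le\Const\bigg(\frac1{N_j}+\sum_{1\le n\le3q^2}\frac{\log q}{nq}\bigg)
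\le\Const q^{-1/4}.
$$
Thus the left-hand side of \eqref{eq_second} is at most $q^{-1/4+o(1)}$, uniformly in
$\lambda\in J$. The claim follows from the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Convergence of the densities}

\begin{Theorem}[Summation]\label{thm_summation}
Let Assumptions \ref{ass_frequencies} and \ref{ass_change} be satisfied, and let
$u,v\in C^2(\T^d)$.
\begin{enumerate}
\item[(a)] For $j$ large enough, independently of $u$ and $v$, one has
$$
\E\,\big\|w_{N_{j+1}}-w_{N_j}\big\|_{\lone(J)}\le q_{j+1}^{-1/50}\|u\|_{C^2}\|v\|_{C^2}.
$$
\item[(b)] Almost surely, the restriction of $\sigma[u,v]$ to $\R\setminus\{0\}$ is
absolutely continuous. Its density $w=w[u,v]$ satisfies, for $j$ as in (a),
\begin{equation}\label{eq_tail}
\E\,\big\|w-w_{N_j}\big\|_{\lone(J)}\le\Const q_{j+1}^{-1/50}\|u\|_{C^2}\|v\|_{C^2}.
\end{equation}
\end{enumerate}
\end{Theorem}

\begin{proof}
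(a) In case (D), we apply Proposition \ref{prop_time} with $N=N_j$ and $N'=N_{j+1}$. Since
$R_j=q_j$, we have $q^{1/5}I\le q^{1/5-1/4+o(1)}=q^{-1/20+o(1)}$.

In case (R), we apply it with $N=q^3$ and $N'=N_{j+1}$. Since $R_j\le q^{1+o(1)}$, we have
$q^{1/5}I\le q^{-4/5+o(1)}$. The remaining difference $w_{q^3}-w_{N_j}$ is estimated in
Lemma \ref{lemma_average}.

In both cases, Lemma \ref{lemma_approx} allows us to pass from $w^j_N,w^j_{N'}$ to
$w_N,w_{N'}$. The total is at most $q^{-1/40+o(1)}\|u\|_{C^2}\|v\|_{C^2}$, which proves
(a).

(b) We have $\sum_{l\ge j}q_{l+1}^{-1/50}\le\Const q_{j+1}^{-1/50}$. So (a) implies that,
almost surely, the sequence $(w_{N_j})$ converges in $\lone(J)$ for every $K$, and that its
limit $w$ satisfies \eqref{eq_tail}. By Lemma \ref{lemma_densities}(a), the measures
$\sigma[u,v]$ and $w\,\d\lambda$ coincide on $\R\setminus\{0\}$.
\end{proof}

\section{Lebesgue spectrum}\label{section_Lebesgue}

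\subsection{Spectral multiplicity}\label{section_multiplicity}

The absolutely continuous part of $H$ is multiplication by $\lambda$ in a direct integral
$\int_\R^\oplus\d\lambda\,\mathfrak h_\lambda$, where a priori some of the spaces
$\mathfrak h_\lambda$ could be trivial. For almost every $\lambda$, the density
$w[u,v](\lambda)$ is the scalar product in $\mathfrak h_\lambda$ of the components of
$u/\tau$ and $v/\tau$. Hence, for any $u_1,\ldots,u_M\in C^2(\T^d)$,
\begin{equation}\label{eq_rank}
\dim\mathfrak h_\lambda\ge
\mathop{\rm rank}\big(w[u_m,u_{m'}](\lambda)\big)_{m,m'=1}^M
\quad\hbox{for almost every $\lambda$.}
\end{equation}

\begin{Proposition}\label{prop_multiplicity}
Let Assumptions \ref{ass_frequencies} and \ref{ass_change} be satisfied, and let $M\ge1$.
Then, almost surely, $\dim\mathfrak h_\lambda\ge M$ for almost every $\lambda\in J$.
\end{Proposition}

\begin{proof}
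In this proof, constants may also depend on $M$.

(i) We construct the test functions. Fix $\ell\in(0,1/2)$ such that $\ell K\max\tau\le1$
for all values of the $\xi_j$, and fix $h\in C^\infty_{\rm c}\big((0,\ell)\big)$ with
$h\ge0$ and $\int h=1$. Fix also real functions
$g_1,\ldots,g_M\in C^\infty_{\rm c}\big((0,1)\big)$ with disjoint supports and
$\int g_m^2=1$. Each $z\in\T^d$ can be written uniquely as $z=y+r\omega^j$ with $y_3=0$
and $r\in[0,1)$, and $\d z=\d y\,\d r$. Representing $y_1$ and $y_2$ in $[0,1)$, we set
$$
u_m(y+r\omega^j):=G_m(y)h(r),\qquad
G_m(y):=\sqrt{q_jq_{j+1}}\,g_1\big(q_jy_{\iota(j)}\big)g_m\big(q_{j+1}y_{\iota(j+1)}\big).
$$
These functions are smooth and not random. They satisfy $\int\d y\,G_m^2=1$ and
\begin{equation}\label{eq_norms}
\|u_m\|_{(j)}\le\Const q_j^2,\qquad\|u_m\|_{C^2}\le\Const q^3.
\end{equation}

Suppose that $u_m(z)u_{m'}(z+s\omega^j)\ne0$, and write $z=y+r\omega^j$ and
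$z+s\omega^j=y'+r'\omega^j$. Then $n:=s+r-r'$ is an integer, $|s-n|<\ell$ and
$y'=y+n\omega^j$. For $l\in\{j,j+1\}$, both $y_{\iota(l)}$ and $y'_{\iota(l)}$ lie in
$(0,1/q_l)$, and they differ by $np_l/q_l$ modulo $1$. So they are equal, and $q_l$ divides
$n$. It follows that
\begin{equation}\label{eq_returns}
\Sigma_j[u_m,u_m]\subset P_j\Z+(-\ell,\ell),\qquad
\Sigma_j[u_m,u_{m'}]=\varnothing\quad\hbox{if $m\ne m'$.}
\end{equation}

(ii) We compute the densities $w_1^j$. By \eqref{eq_returns}, we have
$w_1^j[u_m,u_{m'}]=0$ if $m\ne m'$, and only the times $|s|<\ell$ contribute to
$w_1^j[u_m,u_m]$. Since $|\lambda\Theta_r^j(y)|\le1$ for $\lambda\in J$ and
$r\in(0,\ell)$, we get
$$
w_1^j[u_m,u_m](\lambda)
=\frac1{2\pi}\int\d y\,G_m(y)^2
\bigg|\int_0^\ell\d r\,h(r)\e^{-i\lambda\Theta_r^j(y)}\bigg|^2
\ge c_0:=\frac{\cos^2(1)}{2\pi}.
$$

(iii) We compare $w_1^j$ with the true density. For each pair $(u_m,u_{m'})$, write
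$$
w-w_1^j=\big(w-w_{N_{j+1}}\big)+\big(w_{N_{j+1}}-w^j_{N_{j+1}}\big)
+\big(w^j_{N_{j+1}}-w_1^j\big).
$$
By \eqref{eq_tail}, Lemma \ref{lemma_approx} and \eqref{eq_norms}, the first two terms have
expected $\lone(J)$ norm at most $\Const q^6q_{j+2}^{-1/50}$, which tends to $0$. To the
third term we apply Proposition \ref{prop_time} with $N=1$. As $R_j$ divides $P_j$,
\eqref{eq_returns} gives
$$
I\le\Const\sum_{n\ge1}(nP_j)^{-2}\le\Const q^{-2}.
$$
By \eqref{eq_norms}, the expected norm of the third term is thus at most
$q^{-1/40+o(1)}$. Consequently,
$$
X_j:=\sum_{m,m'=1}^M\big\|w[u_m,u_{m'}]-w_1^j[u_m,u_{m'}]\big\|_{\lone(J)}
$$
satisfies $\lim_{j\to\infty}\E X_j=0$. By Fatou's lemma, $\liminf_{j\to\infty}X_j=0$ almost
surely.

(iv) By (ii), the matrix $\big(w_1^j[u_m,u_{m'}](\lambda)\big)$ is diagonal with diagonal
entries at least $c_0$. So the matrix in \eqref{eq_rank} is invertible whenever the moduli
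of the entries of the difference of the two matrices add up to less than $c_0$. By Markov's
inequality, the set $\{\lambda\in J\mid\dim\mathfrak h_\lambda<M\}$ therefore has Lebesgue
measure at most $X_j/c_0$. This set does not depend on $j$, so it has measure zero by
(iii).
\end{proof}

We can now state the main result.

\begin{Theorem}[Countable Lebesgue spectrum]\label{thm_main}
Let $d\ge3$, and let Assumptions \ref{ass_frequencies} and \ref{ass_change} be satisfied.
Then, the flow of the vector field $\omega/\tau$ on $\T^d$ has countable Lebesgue spectrum
in case (D), and it has almost surely countable Lebesgue spectrum in case (R).
\end{Theorem}

\begin{proof}
The countably many vectors $\e^{2\pi ik\cdot z}/\tau$, $k\in\Z^d$, span a dense subspace of
$\H$. So Theorem \ref{thm_summation}(b) implies that, almost surely, $H$ is purely
absolutely continuous on $\ker(H)^\perp$. The flow has the same orbits as the ergodic
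linear flow of $\omega$, so $\ker(H)$ consists of the constants. Finally, Proposition
\ref{prop_multiplicity}, applied for all $K$ and $M$, shows that almost surely
$\dim\mathfrak h_\lambda=\infty$ for almost every $\lambda\in\R$.
\end{proof}

\begin{Remark}
Some lower bound on the amplitudes is needed. Let $d=3$, and consider case (D) with the
last condition in \eqref{eq_amplitudes} replaced by
$\liminf_{j\to\infty}q_jq_{j+1}|a_j|=0$. Only the harmonics $j$ and $j+1$ survive in
$\overline\tau$, so that
$$
\big\|\Theta_{P_j}-P_j\tau_*\big\|_\infty
\le P_j\big(|a_j|+|a_{j+1}|\big)+\Const P_j^2q_{j+2}^{-1}.
$$
The right-hand side tends to $0$ along a subsequence, and $P_j\omega\to0$ in $\T^3$. Hence
$\Phi_{P_j\tau_*}$ tends uniformly to the identity along that subsequence, and the spectrum
is purely singular by the Riemann-Lebesgue lemma.
\end{Remark}

\subsection{Analytic time changes}

The conditions \eqref{eq_amplitudes} are compatible with analyticity as soon as
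\begin{equation}\label{eq_growth}
\lim_{j\to\infty}\frac{\log q_{j+1}}{q_j}=\infty.
\end{equation}

\begin{Example}[Explicit flows]\label{ex_explicit}
If $q_{j+1}\ge\exp(q_j^3)$, then $\tau_*=1$ and $a_j=\e^{-q_j^2}$ satisfy
\eqref{eq_amplitudes}. So case (D) of Theorem \ref{thm_main} applies to the entire function
\eqref{eq_example}, in every dimension $d\ge3$.

If only \eqref{eq_growth} is assumed, one can take $\tau_*=1$ and
$a_j=\e^{-q_j}/\int_0^1\d r\,\e^{2\pi ir\delta_j}$. For $d=3$, the flow is then the special
flow over the rotation by $(\alpha_1,\alpha_2)$ under the roof function
$$
1+\sum_{j\ge1}\e^{-q_j}\cos\big(2\pi q_jy_{\iota(j)}\big).
$$
Roof functions of this form are those shown to give mixing flows in \cite{Fay02}. Theorem
\ref{thm_main} determines their spectrum under \eqref{eq_growth}, which is more restrictive
than the growth condition of that paper.
\end{Example}

\begin{Theorem}[Analytic time changes]\label{thm_analytic}
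Let $d\ge3$. There exists a dense set of vectors $\omega\in\R^d$, with rationally
independent components, for which the following holds. For each positive function
$\tau_*\in C^3(\T^3)$ and all $r,\varepsilon>0$, there exists a positive function $\tau$
such that
\begin{enumerate}
\item[(i)] $\tau-\tau_*$ extends to an entire function with modulus less than
$\varepsilon$ on $\{|\im z|\le r\}$,
\item[(ii)] the flow of $\omega/\tau$ on $\T^d$ has countable Lebesgue spectrum.
\end{enumerate}
In particular, $\tau$ is real-analytic if $\tau_*$ is real-analytic.
\end{Theorem}

\begin{proof}
Multiplying $\omega$ by a nonzero number only rescales time. By Remark \ref{rem_dense}, the
nonzero multiples of the vectors satisfying Assumption \ref{ass_frequencies} and
\eqref{eq_growth} are dense in $\R^d$. For a vector satisfying these two conditions, set
$$
a_j:=\varepsilon'\exp\Big(-\sqrt{q_j\log q_{j+1}}\,\Big),\quad\varepsilon'>0.
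$$
By \eqref{eq_growth}, we have $\log a_j/\log q_{j+1}\to0$ and $\log a_j/q_j\to-\infty$.
Since $|k_j|\le\Const q_j$, the series $\sum_ja_j\e^{2\pi|k_j|r'}$ converges for every
$r'>0$. So, if $\varepsilon'$ is small enough, then \eqref{eq_amplitudes} holds, and (i)
holds for all $\xi_j$ in the unit disc. By case (R) of Theorem \ref{thm_main}, (ii) holds
for almost every choice of the $\xi_j$.
\end{proof}

\end{document}
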